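\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\allowdisplaybreaks

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}

\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\bx}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\cork}{\operatorname{cork}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\MA}{\operatorname{MA}}

\begin{document}

\title[Waring's problem with $k+3$ variables]{The asymptotic in Waring's problem over function fields with $k+3$ variables}
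\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove the asymptotic in Waring's problem for $s\geq k+3$ summands over every global function field of large characteristic, for every target and with a power saving, once the solutions on one fixed hypersurface are discarded. Earlier results required $s>2k$ over $\F_q[T]$ and about $4k$ summands over other function fields. Some solutions must be discarded when $s\leq 2k$, and the statement is false for $s=k+2$. We treat the minor arc contribution as a complex of sheaves on the space of targets, and pass from a bound on average to a bound at each target by an inclusion--exclusion over the zeroes of one summand.\end{abstract}

\maketitle

\section{Introduction}

Hardy and Littlewood showed that, if $s$ is large in terms of $k$, the number of ways to write an integer $n$ as a sum of $s$ positive $k$th powers is asymptotic to $n^{s/k-1}$ times a product of local densities. The main term makes sense as soon as $s$ is slightly larger than $k$. However, an argument that bounds the minor arcs in absolute value needs $s>2k$, even with square-root cancellation in the exponential sums. In this paper we pass this barrier over function fields.

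Let $\F_q$ be a finite field of characteristic $p$. For $f\in \F_q[T]$ of degree at most $ke$, the expected number of solutions of $\sum_{i=1}^s a_i^k=f$ with $\deg a_i\leq e$ is
\begin{equation}\label{poly-mt} q^{e(s-k)+s-1}\,\ell_\infty(f)\prod_{\pi \textrm{ prime}}\ell_\pi(f),\end{equation}
where
\[ \ell_\pi(f)=\lim_{j\to\infty} q^{-j(s-1)\deg \pi}\,\#\Bigl\{\mathbf b\in (\F_q[T]/\pi^j)^s \Bigm| \sum_{i=1}^s b_i^k\equiv f \bmod \pi^j\Bigr\}\]
and $\ell_\infty(f)$ is the same density for $T^{ke}f(1/T)$ at the prime $T$.

This problem goes back to Kubota~\cite{Kubota}. Yamagishi~\cite{Yamagishi} proved the asymptotic with about $2k^2$ variables when $p>k$, and Glas and Hochfilzer~\cite{GH} proved it for seven cubes. Building on an idea of Pugin~\cite{Pugin}, Sawin~\cite[Theorems 1.2 and 1.4]{Sawin} bounded the minor arc sums through their singular loci. For large $p$ and $q$ he obtained the asymptotic for $s>4k-6+\frac{4}{k}$, over any function field. Over $\F_q[T]$, Hase-Liu~\cite[Theorem 1]{HL-Waring} then reached $s>2k$, for $p>(k-1)^2$ and $q$ large.

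If all solutions are counted, the range $s>2k$ cannot be improved~\cite[Proposition 2]{HL-Waring}. The reason is that summands can cancel in pairs, which gives about $q^{\lfloor s/2\rfloor e}$ representations of $0$. Such solutions lie on a hypersurface, so it is natural to remove a hypersurface, as one does in Manin's conjecture. We determine exactly how many variables are then needed.

\begin{theo}\label{intro-poly} Fix integers $k\geq 3$ and $s\geq k+3$. There are a nonzero form $G_0\in\mathbb Z[x_1,\dots,x_{s-1}]$ and constants $p_0,\theta>0$ with the following property. Suppose $p\geq p_0$, and let $G$ be any nonzero form in $\F_q[x_1,\dots,x_{s-1}]$ divisible by $G_0$, for instance $G_0$ itself. Then for all $e$ and all $f\in\F_q[T]$ of degree at most $ke$,
\[ \#\Bigl\{\mathbf a\in\F_q[T]^s \Bigm| \deg a_i\leq e,\ \sum_{i=1}^s a_i^k=f,\ G(a_1,\dots,a_{s-1})\neq 0\Bigr\}\]
is $1+O_{k,s,q,\deg G}(q^{-\theta e})$ times \eqref{poly-mt}.\end{theo}

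For example, we obtain an asymptotic for six cubes and for seven fourth powers. In particular, for $s\geq k+3$ the number of all representations of any $f$ is at least $1-o(1)$ times the prediction \eqref{poly-mt}.

Theorem \ref{intro-poly} is the case $C=\mathbb P^1$ of a result for curves. Let $C$ be a smooth, projective, geometrically irreducible curve of genus $g$ over $\F_q$, let $L$ be a line bundle of degree $e$ on $C$, and let $f\in H^0(C,L^k)$. For a closed point $v\in|C|$, define $\ell_v(f)$ as above, using the local ring at $v$ and any local generator of $L$.

\begin{theo}\label{intro-curve} Fix $k\geq 3$ and $s\geq k+3$. One can choose $G_0,p_0,\theta$, depending only on $k$ and $s$, so that for $p$ and $G$ as in Theorem \ref{intro-poly} and all $C,L,f$ we have
\begin{multline*} \#\Bigl\{\mathbf a\in H^0(C,L)^s \Bigm| \sum_{i=1}^s a_i^k=f,\ G(a_1,\dots,a_{s-1})\neq 0\Bigr\}\\ =\bigl(1+O_{k,s,q,g,\deg G}(q^{-\theta e})\bigr)\,q^{e(s-k)+(s-1)(1-g)}\prod_{v\in|C|}\ell_v(f).\end{multline*}\end{theo}

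The number of variables in these statements is best possible.

\begin{prop}\label{intro-sharp} Let $k\geq 3$, $s=k+2$ and $p>k$. For every nonzero form $G_0\in\F_p[x_1,\dots,x_{s-1}]$, there are a power $q$ of $p$ and a nonzero form $G$ over $\F_q$ divisible by $G_0$ such that, for $f=0$, the count in Theorem \ref{intro-poly} is not asymptotic to \eqref{poly-mt}.\end{prop}

We do not know whether $k+2$ variables suffice when $f\neq 0$. Also, our proof does not make $G_0$ or $p_0$ explicit, whereas the conditions on $p$ and $q$ in \cite{Sawin,HL-Waring} are explicit.

\subsection{Outline of proof} Put $n=s-1$. We sum, over the last variable $a$, the number of representations of $f-a^k$ by $n$ powers. The minor arc contribution to the number of representations of $c$ by $n$ powers is the trace function of a complex $\cE$ on the space of all $c$. Singular locus bounds show that $\cE$ is small on average, in the sense that it lies in low perverse degrees. The difficulty is to restrict it to the thin subvariety $\{f-a^k\}$.

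This subvariety is cut out by about $e$ blocks of equations, each saying that $k$ zeroes of $f-c$ coincide. We perform an inclusion--exclusion over the blocks in the derived category, truncated after $m$ blocks, where $m$ is a small multiple of $e$. The bound on average controls the terms with few blocks. The remainder comes from a complex on a cone that contains the solutions and their limits at infinity. This complex vanishes unless the $n$ summands have about $m$ common zeroes or define a curve whose tangent bundle is far from positive. The truncation costs $m$ in cohomological degree, while that locus has codimension about $(n-k)m\geq 2m$.

To bound the codimension, we break a curve of large degree into many curves of bounded degree. This reduces us to a statement in characteristic zero about subvarieties of the Fermat hypersurface, which we prove with the minimal model program.

Several ideas are borrowed. The major arcs are those of \cite{HL-genus,Sawin}, and splitting cohomology into major and minor arcs is due to Browning and Sawin~\cite{BS}. Lemma \ref{dual} is a variant of Sawin's tangent space calculation, and sorting the minor arcs by the codimension of the singular locus is the method of \cite{HL-Waring}. Bounding an error term by the dimension of a singular set goes back to Hooley and Katz~\cite{Hooley}, and a weighted degeneration is used in the circle method in \cite{HL-Birch}. The local model in Lemma \ref{good} adapts Drinfeld's proof of the Grinberg--Kazhdan theorem~\cite{Drinfeld}. The principle that Fujita invariants control non-free curves comes from Lehmann, Riedl and Tanimoto~\cite{LRT}, and Lemma \ref{comb} is an explicit form of bend-and-break with many fixed points~\cite{MM,JLR}.

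\section{Preliminaries}

In this section schemes are separated and of finite type over $\overline{\F}_q$. A \emph{complex} is an object of $D^b_c(-,\Ql)$, all functors are derived, and we omit Tate twists in geometric statements. We write $\one_A$ for the constant sheaf on a locally closed set $A$, extended by zero. We fix a nontrivial additive character $\psi$ of $\F_q$, with Artin--Schreier sheaf $\mathcal L_\psi$.

\subsection{Perverse degree} Define
\[ \pd\cF=\max_i\bigl(i+\dim\operatorname{supp}\mathcal H^i(\cF)\bigr),\]
the largest degree in which $\cF$ has perverse cohomology.

\begin{lemma}\label{pd}
\begin{enumerate}
\item The perverse degree of an extension is at most the larger of those of its two terms. If $\rho$ is quasi-finite, then $\pd\rho^*\cF$ is at most $\pd\cF$ and depends only on $\cF$ and the image of $\rho$.
\item If the fibers of $\rho$ meet the support of $\cF$ in dimension at most $b$, then $\pd\rho_!\cF\leq\pd\cF+b$.
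\item If $i$ is the inclusion of the zero locus of $b$ functions, then $\pd(i^!\cF[2b])\leq\pd\cF-b$.
\item On a vector space of dimension $N$, the Fourier transform $\cF\mapsto \operatorname{pr}_{2!}(\operatorname{pr}_1^*\cF\otimes\mathcal L_\psi)[N]$ preserves $\pd$.
\item Let $\Gm$ act linearly on $\A^u$ with positive weights and trivially on $S$. Let $\rho\colon\A^u\times S\to S$ be the projection and $z$ its zero section. Then $\rho_!\cF\cong z^!\cF$ for every equivariant complex $\cF$.
\end{enumerate}\end{lemma}

\begin{proof} Part (1) follows from the definition and (2) is \cite[4.2.4]{BBD}. Part (3) follows by induction from the case $b=1$, which is \cite[4.1.10]{BBD}. Part (4) is \cite[Th\'eor\`eme 1.3.2.3]{Laumon} and (5) is a case of \cite[Lemma 6]{Braden}.\end{proof}

We will use the estimate of Katz~\cite{Katz1999} in the following form.

\begin{lemma}\label{katz} Let $P$ be a polynomial of degree at most $k$ on $\A^u$, where $p\nmid k$. If the critical locus of its degree $k$ part has dimension at most $b$, then $H^i_c(\A^u,\mathcal L_\psi(P))=0$ for $i>u+b$.\end{lemma}

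\begin{proof} We may assume $b<u$. By Bertini's theorem, the degree $k$ part is nonsingular on the kernel of a general linear map $\A^u\to\A^b$. By \cite[\S8]{WeilI}, the cohomology of each fiber of this map lies in degree $u-b$. The base adds at most $2b$.\end{proof}

\subsection{Inclusion--exclusion for complexes}\label{ss-blocks} Let $\cP$ be equidimensional and let $y=(y_1,\dots,y_M)\colon\cP\to(\A^b)^M$ be smooth. Put $\Sigma=y^{-1}(0)$. For $S\subseteq\{1,\dots,M\}$, let $\cP_S$ be the locus where $y_l=0$ for all $l\in S$.

On $\A^b$, let $\delta=\one_{\{0\}}$ and $\cU=\Ql[2b]$. The Gysin map fits in a triangle
\begin{equation}\label{gysin} \cJ\to\delta\to\cU,\end{equation}
where $\cJ$ is a shift of the $*$-extension of the constant sheaf from $\A^b\setminus\{0\}$. In particular, the $!$-restriction of $\cJ$ to $0$ vanishes.

A \emph{kernel} is a complex $\cG=\bigotimes_l y_l^*\cG_l$ with each $\cG_l\in\{\delta,\cU,\cJ\}$. Given an integer $m\geq 0$, we say that $\cG$ has \emph{type I} if no factor is $\delta$ and at most $m$ factors are $\cJ$. It has \emph{type II} if exactly $m+1$ factors are $\cJ$. For a complex $\cF$ on a scheme $Y$ over $\cP$, let $i$ be the inclusion of the inverse image of $\Sigma$ and put
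\[ T_\cG\cF=i^!(\cF\otimes\cG).\]
This functor commutes with proper pushforward and smooth pullback.

\begin{lemma}\label{blocks}
\begin{enumerate}
\item $i^*\cF$ is an iterated extension of complexes $T_\cG\cF$ with $\cG$ of type I or II.
\item Suppose that $j$ factors of $\cG$ are $\cJ$, and that $\pd(\cF|_{\cP_S})\leq\dim\cP_S+\beta$ for all $S\subseteq\{l\mid\cG_l\neq\cU\}$. Then $\pd T_\cG\cF\leq\dim\Sigma+\beta+j$.
\item Suppose that $\cG_l=\cJ$. Let $\vartheta\colon Y\to\mathcal R$ be a morphism such that $(\vartheta,y_l)\colon Y\to\mathcal R\times\A^b$ is smooth, and such that $\cF$ and all $y_{l'}$ with $l'\neq l$ are pulled back from $\mathcal R$. Then $T_\cG\cF=0$.
\end{enumerate}\end{lemma}

\begin{proof} When all factors are $\delta$ we have $T_\cG\cF=i^*\cF$. Apply \eqref{gysin} to the first factor, then to the second factor of each resulting term, and so on, stopping whenever a term has $m+1$ factors $\cJ$. This gives (1).

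For (2), $\cJ$ is an extension of $\delta$ and $\cU[-1]$. Hence $\cG$ is an iterated extension of complexes $\one_{\cP_S}[2b_S-j']$, with $S$ as in the statement, $0\leq j'\leq j$, and $b_S=\dim\cP_S-\dim\Sigma$. Since $\Sigma$ is cut out in $\cP_S$ by $b_S$ functions, Lemma \ref{pd}(3) applies.

For (3), smooth base change reduces us to $Y=\mathcal R\times\A^b$. There $\cF\otimes\cG$ is an external product with $\cJ$, and the claim follows from the K\"unneth formula for $i^!$.\end{proof}

\section{The circle method and the major arcs}

We fix $k\geq 3$ and $s\geq k+3$, and write
\[ n=s-1,\qquad d=n-k\geq 2,\qquad F(\bx)=x_1^k+\dots+x_n^k.\]
The form $G_0$ will be chosen in Proposition \ref{curves}, and will be divisible by $x_1F$. Put
\[ m=\lfloor\eta e\rfloor,\qquad \Delta=5k^2m,\qquad r=\lfloor\eta' e\rfloor,\]
where $\eta>0$ is sufficiently small in terms of $k$ and $s$, and $\eta'>0$ is sufficiently small in terms of $k,s,\eta$. We then take $p_0$ large in terms of these. We may assume that $e$ is large in terms of $k,s,g$. In particular $g\leq r$ and $e/p\leq r$. Implied constants depend only on $k$ and $s$ unless indicated, and not on $\eta$ or $\eta'$.

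Let $V=H^0(C,L)$, $W=H^0(C,L^k)$ and $N=\dim W$. We view these vector spaces also as varieties. Fix a closed point $\pi$ of degree $r$ and $\xi\in H^0(\pi,L)^n$ with $G_0(\xi)\neq0$. Put
\[ U=\{\bx\in V^n\mid \bx|_\pi=\xi\},\qquad \nu=\dim U-N=de+O(r),\qquad \Lambda=\nu+\dim V.\]
Let $R(\pi,\xi)$ be the number of $(\bx,a)\in U\times V$ with $F(\bx)+a^k=f$. By orthogonality,
\[ R(\pi,\xi)=\sum_{\alpha\in W^\vee}I(\alpha),\qquad I(\alpha)=q^{-N}\sum_{\bx\in U,\ a\in V}\psi\bigl(\alpha(F(\bx)+a^k-f)\bigr).\]

As in \cite[\S3]{Sawin}, $\alpha$ \emph{factors through} an effective divisor $Z$ if it kills $H^0(C,L^k(-Z))$, and $\deg\alpha$ is the least degree of such a $Z$. If $\alpha$ factors through two divisors of degree at most $\Delta$, then it factors through their intersection, by the proof of \cite[Lemma 3.3]{Sawin}. So each $\alpha$ with $\deg\alpha\leq\Delta$ comes from a unique divisor $Z_\alpha$ of degree at most $\Delta$ and a \emph{primitive} linear form on $H^0(Z_\alpha,L^k)$, meaning one that factors through no smaller divisor. These $\alpha$ are the major arcs. The minor arc contribution is
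\[ \MA=\sum_{\deg\alpha>\Delta}I(\alpha).\]

Define $\sigma(1)=1$, $\sigma(j)=2$ for $2\leq j\leq k$, and $\sigma(j+k)=\sigma(j)+2$. Since $n\geq k+2\geq5$, we have
\begin{equation}\label{sigma} 2j-n\sigma(j)\leq\begin{cases}-3&\textrm{if }j=1,\\ -4\max(1,j/k)&\textrm{if }j\geq2.\end{cases}\end{equation}
One checks this for $j\leq k+1$, and adding $k$ to $j$ lowers the left side by at least $4$.

\begin{lemma}\label{major} Let $n_\xi$ be the number of $b\in H^0(\pi,L)$ with $F(\xi)+b^k=f|_\pi$. Then
\[ \Bigl|\sum_{\deg\alpha\leq\Delta}I(\alpha)-q^\Lambda n_\xi\prod_{v\neq\pi}\ell_v(f)\Bigr|\leq q^{\Lambda-m+O(r)}\]
and
\[ \sum_{\Delta-2g<\deg\alpha\leq\Delta}|I(\alpha)|\leq q^{\Lambda-m+O(r)}.\]
The second bound also holds over every finite extension of $\F_q$.\end{lemma}

\begin{proof} For $\deg\alpha\leq\Delta$, restriction from $V$ to $Z_\alpha+\pi$ is surjective. So $q^{-\Lambda}I(\alpha)$ is a product of normalized local sums, one for each point $v$ of $Z_\alpha$. Let $j$ be the multiplicity of $v$ in $Z_\alpha$ and let $q_v=q^{\deg v}$.

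If $v\neq\pi$, each variable contributes at most $kq_v^{-\sigma(j)/2}$, by \cite[Lemma 3.6]{Sawin}. There are at most $q_v^j$ primitive forms. By \eqref{sigma}, the absolute values of the local sums at $v$, weighted by $q_v^{j/4k}$ and summed over all $j\geq 1$ and all primitive forms, add up to $O(q_v^{-5/4})$. If $v=\pi$, the local sum vanishes for $j\geq2$ because $\xi_1\neq0$.

Taking the Euler product, the whole singular series, in absolute value and with weight $q^{\deg Z/4k}$, is at most $q^{O(r)}$. So its terms with $\deg Z>\Delta-2g$ contribute at most $q^{-m+O(r)}$. The same argument applies over an extension, where $\pi$ may split. Finally, the Euler factor of the singular series is $\ell_v(f)$ at $v\neq\pi$ by \cite[Lemma 3.7]{Sawin}, and is $n_\xi$ at $\pi$ by orthogonality.\end{proof}

We now introduce the corresponding complexes. For a locally closed $\Gamma\subseteq W^\vee$, let $\operatorname{pr}\colon U\times\Gamma\times W\to W$ be the projection, write $c$ for the coordinate on $W$, and put
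\[ \cK_\Gamma=\operatorname{pr}_!\mathcal L_\psi\bigl(\alpha(F(\bx)-c)\bigr)[2N](N).\]
Then $\cK=\cK_{W^\vee}$ is the $!$-pushforward of $\Ql$ along $F\colon U\to W$. Put $\cE=\cK_{\{\deg\alpha>\Delta\}}$, so that we have a triangle
\begin{equation}\label{arcs} \cE\to\cK\to\cK_{\{\deg\alpha\leq\Delta\}}.\end{equation}
Let $\varphi\colon V\to W$ be the map $a\mapsto f-a^k$. We will prove the following in Section \ref{s-minor}.

\begin{prop}\label{key} We have $H^i_c(V_{\overline\F_q},\varphi^*\cE)=0$ for $i>2\Lambda-m+O(r)$.\end{prop}

\begin{lemma}\label{minor} Proposition \ref{key} implies $|\MA|\leq 2^{O(e)}q^{\Lambda-m/2+O(r)}$.\end{lemma}

\begin{proof} Choose line bundles $\mathcal M_0$ and $\mathcal M_1$ on $C$ of degrees $\Delta$ and $\Delta-1$. Let $h_i(\alpha)$ be the dimension of the space of $b\in H^0(\mathcal M_i)$ such that $\alpha$ kills $b\cdot H^0(L^k\otimes\mathcal M_i^{-1})$. It is $0$ if $\deg\alpha>\Delta$, and is $h^0(\mathcal M_i(-Z_\alpha))$ otherwise. So the weight $q^{h_0(\alpha)}-q^{h_1(\alpha)+1}$ equals $1-q$ for $\deg\alpha>\Delta$, vanishes for $\deg\alpha\leq\Delta-2g$, and has size at most $q^{2g+2}$ in between. Let $\mathcal W$ be the sum of $I(\alpha)$ against this weight, and use a subscript $j$ for the same sums over $\F_{q^j}$. By Lemma \ref{major},
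\begin{equation}\label{weighted} |\mathcal W_j-(1-q^j)\MA_j|\leq q^{j(\Lambda-m+O(r))}.\end{equation}

The sum $\MA_j$ is the trace of the $j$th power of Frobenius on the cohomology in Proposition \ref{key}, and $H^i_c$ has weights at most $i$ by \cite{WeilII}. Hence $\limsup_j|\mathcal W_j|^{1/j}\leq q^{\Lambda-m/2+O(r)}$.

On the other hand, $\sum_\alpha q^{h_i(\alpha)}I(\alpha)$ is a power of $q$ times the sum of $\psi(\alpha(F(\bx)+a^k-f+bb'))$ over $\bx$, $a$, $\alpha$, $b\in H^0(\mathcal M_i)$ and $b'\in H^0(L^k\otimes\mathcal M_i^{-1})$. The phase is a polynomial of degree at most $k+1$ in $O(e)$ variables. By Katz's bound for Betti numbers~\cite[Theorem 10]{Katz2001}, $\mathcal W_j$ is a sum of $2^{O(e)}$ terms $\pm\lambda^j$, with signs and numbers $\lambda$ independent of $j$. After canceling equal terms, every remaining $\lambda$ has $|\lambda|\leq\limsup_j|\mathcal W_j|^{1/j}$. Now take $j=1$ and use \eqref{weighted} again.\end{proof}

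We also need the structure of the major arc complex. Let $S$ be a scheme with a family $Z$ of effective divisors on $C$. We say that a complex on $S\times W$ \emph{has period $Z$} if it is pulled back, by restriction to $Z$, from the vector bundle over $S$ with fibers $H^0(Z,L^k)$.

\begin{lemma}\label{major-complex} Over $\overline\F_q$, the complex $\cK_{\{\deg\alpha\leq\Delta\}}$ is an iterated extension of complexes $\cK_\lambda$, indexed by partitions $\lambda$ of integers at most $\Delta$, with the following properties. Write $\#\lambda$ for the number of parts.
\begin{enumerate}
\item $\cK_\lambda$ is the pushforward of a complex of period $Z$ on $S_\lambda\times W$, where $S_\lambda$ is proper and each divisor $Z$ has degree at most $\Delta$ and at most $\#\lambda$ distinct points.
\item The stalk of $\cK_\lambda$ at $c$ lies in degrees at most $2\nu-2\#\lambda+4r$ if $c\neq0$, and at most $2\nu+4r$ if $c=0$.
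\end{enumerate}\end{lemma}

\begin{proof} Stratify the major arcs by the partition $\lambda$ given by the multiplicities of $Z_\alpha$. Let $S_\lambda$ be the closure of the set of divisors of type $\lambda$ in the symmetric power. The space of pairs consisting of a divisor of type $\lambda$ and a primitive form on it maps properly and bijectively to the stratum. Push forward first to $S_\lambda\times W$. The phase depends on $c$ only through $c|_Z$, so we get (1).

The stalk of this complex at $(Z,c)$ is a tensor product of local complexes, one for each point $v$ of $Z$, placed $2\nu$ degrees higher. Let $j$ be the multiplicity of $v$, let $z$ be a uniformizer, and suppose $v\notin\pi$. For a primitive form $\alpha$ on $\OO_v/z^j$, the complex
\[ R\Gamma_c\bigl(\OO_v/z^j,\mathcal L_\psi(\alpha(x^k))\bigr)[2j]\]
lies in degrees at most $-\sigma(j)$. This is clear for $j=1$. For $j\geq 2$ the units $x$ contribute nothing, as the phase is a nonconstant affine function of the coefficient of $z^{j-1}$. On the nonunits, the phase vanishes if $j\leq k$, and otherwise the substitution $x=zx'$ replaces $j$ by $j-k$ and lowers degrees by $2$.

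Taking $n$ variables and integrating over $\alpha$, the local complex lies in degrees at most $2j-n\sigma(j)$. If $j=1$ and $c(v)\neq0$ we gain one more degree. Indeed, the sheaves on $\Gm$ obtained by integrating over $\bx$ become constant on the cover $\alpha=\beta^k$, so their twists by $\mathcal L_\psi(-\alpha c(v))$ have no $H^2_c$. By \eqref{sigma}, the local complex thus lies in degrees at most $-3$, and at most $-4$ if $c(v)\neq0$. At each of the $r$ points of $\pi$, it vanishes for $j\geq2$ and lies in degrees at most $2$ for $j=1$.

If $c\neq 0$, stratify the divisors $Z$ by their part supported on the finite set $\pi\cup\{c=0\}$. Integrating over the other points adds at most $2$ for each. So every point outside $\pi$ contributes at most $-2$. If $c=0$, every point outside $\pi$ contributes at most $-3+2$. This proves (2).\end{proof}

\section{Polynomial curves on the Fermat hypersurface}

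In this section $\kappa$ is an algebraically closed field and $P_e=H^0(\mathbb P^1_\kappa,\OO(e))$ is the space of polynomials of degree at most $e$. For nonzero $\bx\in P_e^n$, let $j(\bx)$ be the degree of the divisor of common zeroes of the $x_i$ on $\mathbb P^1$. Let $\cN_\bx$ be the kernel of
\[ \OO(e)^n\to\OO(ke),\qquad \mathbf v\mapsto\textstyle\sum_i x_i^{k-1}v_i.\]
It has rank $n-1$ and degree $de+(k-1)j(\bx)$. For $0\leq\mu\leq e$, let $\cork_\mu(\bx)$ be the dimension of the cokernel of the induced map $P_{e-\mu}^n\to P_{ke-\mu}$. Then
\begin{align} \cork_\mu(\bx)&=(k-1)j(\bx)+h^1(\cN_\bx(-\mu)),\label{cork}\\ h^0(\cN_\bx(-\mu))&=de-(n-1)(\mu-1)+\cork_\mu(\bx).\label{ker}\end{align}
In particular $\cork_\mu$ is nondecreasing in $\mu$. The goal of this section is the following bound.

\begin{prop}\label{curves} There are $\epsilon,\epsilon'\in(0,\frac14)$ and a nonzero form $G_0\in\mathbb Z[x_1,\dots,x_n]$ divisible by $x_1F$, depending only on $k$ and $n$, such that the following holds when $\operatorname{char}\kappa$ and $e$ are large in terms of $k$ and $n$. For $0\leq j\leq\epsilon'e$, the set
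\[ \{\bx\in P_e^n\mid F(\bx)=t^{ke},\ G_0(\bx)\neq0,\ \cork_{\lfloor\epsilon e\rfloor}(\bx)\geq(k-1)j\}\]
has dimension at most $d(e-j)+n$.\end{prop}

We begin over $\mathbb C$. Let $X\subset\A^n$ be the hypersurface $F=1$, let $\overline X$ be its closure in $\mathbb P^n$, and let $X_\infty=\overline X\setminus X$. Both $\overline X$ and $X_\infty$ are smooth, and $\mathcal T=T_{\overline X}(-\log X_\infty)$ fits in an exact sequence
\begin{equation}\label{euler} 0\to\mathcal T\to\OO(1)^n\to\OO(k)\to0.\end{equation}
Call a point of $X$ \emph{generic} if it lies on no proper subvariety of $X$ defined over $\overline{\mathbb Q}$. A \emph{test variety} is a smooth projective variety $Y$ of positive dimension with a morphism $\chi\colon Y\to\overline X$, birational onto a proper subvariety containing a generic point, such that $D=(\chi^*X_\infty)_{\rm red}$ has simple normal crossings. We write $H$ for the pullback of the hyperplane class.

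\begin{lemma}\label{fujita} There is $\epsilon_0\in(0,1)$ such that $K_Y+D+(d-\epsilon_0)H$ is pseudoeffective for every test variety $Y$.\end{lemma}

\begin{proof} Spread $(Y,D,\chi)$ out to a family of normal crossings pairs over a smooth variety over $\overline{\mathbb Q}$, of which $Y$ is a geometric generic fiber. The total space dominates $\overline X$. Its logarithmic tangent bundle, restricted to $Y$, is an extension of a trivial bundle by $T_Y(-\log D)$, and maps generically onto $\chi^*\mathcal T$. Choosing a suitable constant subbundle of the trivial quotient, we obtain
\begin{equation}\label{extension} 0\to T_Y(-\log D)\to\mathcal T'\to\OO_Y^{\,b}\to0,\qquad b=\dim X-\dim Y>0,\end{equation}
and a generically bijective map $\mathcal T'\to\chi^*\mathcal T$. By \eqref{euler}, its determinant is a nonzero section of $K_Y+D+dH$. So the least real number $t$ for which $K_Y+D+tH$ is pseudoeffective satisfies $t\leq d$. We must bound $t$ away from $d$, and may assume $t>d-1$.

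For small $\zeta>0$ we have $D+tH\sim_{\mathbb R}(D-\zeta\chi^*X_\infty)+(t+\zeta)H$. Since $H$ is big and base point free, this is $\mathbb R$-linearly equivalent to a big klt boundary. By \cite[Theorem 1.2 and Corollary 3.9.2]{BCHM}, $K_Y+D+tH$ has a minimal model on which it is semiample. It is not big, so the associated fibration has fibers of positive dimension. Take a test variety birational to $Y$ that dominates both $Y$ and the minimal model. On it, $K+D+tH$ is the pullback of the semiample divisor plus an effective divisor exceptional over the minimal model. Now restrict to a general fiber, chosen to contain a generic point. Renaming this fiber $Y$, we obtain a test variety and a birational morphism $\beta\colon Y\to Y'$ to a normal projective variety such that
\[ K_Y+D+tH\sim_{\mathbb R}R,\qquad R\textrm{ effective and $\beta$-exceptional}.\]

Let $H_1,\dots,H_d$ be the pullbacks of general hyperplanes and put
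\[ \Theta=D+H_1+\dots+H_{d-1}+(t-d+1)H_d.\]
Then $K_{Y'}+\beta_*\Theta\sim_{\mathbb R}0$, and its pullback is $K_Y+\Theta-R$. So $(Y',\beta_*\Theta)$ is log canonical. Since $H$ is big and $H_d$ is general, $t-d+1$ occurs as a coefficient of $\beta_*\Theta$. By \cite[Theorem 1.5]{HMX}, if numerically trivial projective log canonical pairs of bounded dimension have coefficients in a set satisfying the descending chain condition, then only finitely many coefficients occur. So the values of $t$ cannot form a strictly increasing sequence tending to $d$. It remains to exclude $t=d$.

Suppose $t=d$. Then $\dim Y\geq2$, since on a curve $K_Y+D+dH$ has positive degree. The rational map $\chi'\colon Y'\dashrightarrow\overline X$ is defined outside each one of the three divisors $\beta_*D$, $\beta_*H_1$, $\beta_*H_2$. Indeed, there it is given by rational functions without polar divisors on a normal variety. These three divisors have no common component and occur with coefficient one in $\beta_*\Theta$; here we use $d\geq2$. At most two branches of a reduced boundary pass through a log canonical surface singularity~\cite[Theorem 4.15]{KM}. Cutting by general hyperplanes, we see that the three divisors meet in codimension at least $3$. So $\chi'$ is a morphism outside a set of codimension at least $3$.

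Apply \eqref{extension} to the present $Y$. The pushforward to $Y'$ of the divisor of the determinant is effective and $\mathbb R$-linearly trivial, hence zero. So $\chi'^*\mathcal T$ has a trivial quotient outside a set of codimension $2$. By normality, $\chi'^*\mathcal T^\vee$ has a nonzero section on the domain of $\chi'$. Let $S\subseteq Y'$ be a general complete intersection surface. It is normal, projective and contained in the domain of $\chi'$, and $H^0(S,\chi'^*\mathcal T^\vee)\neq0$. But $H$ is big and base point free on $S$, so $H^0(S,-H)=0$, and $H^1(S,-kH)=0$ by Mumford's vanishing theorem~\cite[Theorem 2]{Mumford}. This contradicts the dual of \eqref{euler}.\end{proof}

Put $\epsilon_1=\epsilon_0/2k$. We next treat curves of a fixed degree.

\begin{lemma}\label{bounded} Let $l$ and $\tau$ be integers with $1\leq\tau\leq\epsilon_0l/2n$. There is a nonzero form $G_0\in\mathbb Z[x_1,\dots,x_n]$ divisible by $x_1F$ such that, if $\operatorname{char}\kappa$ is large, then for all $x\in\kappa^n$ with $G_0(x)\neq0$ and all $c\geq0$,
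\[ \dim\{\gamma\in P_l^n\mid\gamma(0)=x,\ F(\gamma)=F(x),\ \cork_\tau(\gamma)\geq c\}\leq dl-\epsilon_1c.\]\end{lemma}

\begin{proof} The set is empty unless $c\leq kl$. So the conclusion is a constructible condition on $x\in\A^n_{\mathbb Z}$, and it is invariant under scaling. It is therefore enough to prove it over $\mathbb C$ for a generic point $x$ of $X$.

Write $u$ for the variable. Let $B$ be an irreducible component of the set. It is closed and stable under $\gamma(u)\mapsto\gamma(\lambda u)$, so it contains the constant map. The jets modulo $u^\tau$ of curves in $X$ through $x$ form a variety of dimension $(n-1)(\tau-1)$. So $\{\gamma\in B\mid\gamma\equiv x\bmod u^\tau\}$ has an irreducible component $B'$ with
\begin{equation}\label{jets} \dim B\leq\dim B'+(n-1)(\tau-1).\end{equation}
It is again stable under scaling $u$. Hence the closure $Y_0$ of the image of $\gamma\mapsto\gamma(1)$ contains every curve of $B'$. Let $\gamma$ be a general point of $B'$ and put $j=j(\gamma)$. As $F(\gamma)=1$, the only common zero is at infinity, so $\gamma$ has degree $l-j$.

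Suppose $Y_0=X$. The tangent space of $B'$ at $\gamma$ lies in $H^0(\cN_\gamma(-j[\infty]-\tau[0]))$, and by generic smoothness it generates the fiber of this bundle at $1$. So the bundle has no negative summand. Thus $c\leq(k-1)j$ by \eqref{cork}, and
\[ \dim B'\leq h^0(\cN_\gamma(-j-\tau))=d(l-j)-(n-1)(\tau-1).\]
By \eqref{jets}, $\dim B\leq dl-dj\leq dl-\epsilon_1c$.

Suppose $Y_0\neq X$. We claim $\dim B'\leq(d-\epsilon_0)l+n$. This is clear if $Y_0$ is a point. Otherwise resolve the closure of $Y_0$ to get a test variety $Y$. The general curves of $B'$ lift to a dominant family of maps $\mathbb P^1\to Y$ meeting $D$ only at infinity. The tangent space of $B'$ injects into the global sections of $\gamma^*T_Y(-\log D)$, and generates this bundle generically. A pseudoeffective divisor has nonnegative degree on a dominant family, so Lemma \ref{fujita} gives
\[ \dim B'\leq-(K_Y+D)\cdot\gamma+\dim Y\leq(d-\epsilon_0)l+n.\]
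By \eqref{jets}, $\dim B\leq(d-\epsilon_0)l+n\tau\leq dl-\epsilon_0l/2\leq dl-\epsilon_1c$.\end{proof}

The next lemma passes to large degrees without enlarging the characteristic.

\begin{lemma}\label{comb} Let $l,\tau,G_0,\kappa$ be as in Lemma \ref{bounded} and let $e$ be large in terms of $l$. Put $\rho=\lceil\frac{e+1}{l+1}\rceil$ and $\mu'=e+1-\rho(l-\tau+1)$. For all $h\in P_{ke}$ and $c\geq0$,
\[ \dim\{\bx\in P_e^n\mid F(\bx)=h,\ G_0(\bx)\neq0,\ \cork_{\mu'}(\bx)\geq c\}\leq de+2n\rho-\epsilon_1c.\]\end{lemma}

\begin{proof} Note that $\rho\tau-l\leq\mu'\leq\rho\tau$ and $\rho l\leq e$. Let $B$ be an irreducible component of the set. Choose distinct $t_1,\dots,t_\rho\in\kappa$ such that all $G_0(\bx(t_i))$ are nonzero for general $\bx\in B$, and put $Q=\prod_i(t-t_i)$. Expand
\[ \bx=\sum_{j=0}^l\mathbf y_jQ^j,\qquad h=\sum_jh_jQ^j,\qquad\deg\mathbf y_j,\ \deg h_j<\rho.\]
A general fiber $B_0$ of $\bx\mapsto\mathbf y_0$ on $B$ has dimension at least $\dim B-n\rho$.

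Let $\widetilde B$ be the closure of the set of points $(w,w\mathbf y_1,\dots,w^l\mathbf y_l)$ with $w\neq0$ and $\bx\in B_0$. Every component of $\widetilde B$ contains the origin, so its fiber over $w=0$ has dimension at least $\dim B_0$. To a point $(w,\mathbf z_1,\dots,\mathbf z_l)$ attach the vector $\mathbf z=\mathbf y_0+\sum_j\mathbf z_ju^j$ over the ring
\[ A_w=\kappa[t,u]/(Q(t)-wu).\]
For every $w$, this ring has basis $t^iu^j$ with $i<\rho$. For $w\neq0$ it is $\kappa[t]$ and $\mathbf z=\bx$. So two closed conditions hold on all of $\widetilde B$. First, $F(\mathbf z)=\sum_jh_jw^ju^j$. Second, by \eqref{ker}, the map $\mathbf v\mapsto\sum_iz_i^{k-1}v_i$, on vectors of degree at most $l-\tau$ in $u$, has kernel of dimension at least $de-(n-1)(\mu'-1)+c$.

At $w=0$ we have $A_0=\prod_{i=1}^\rho\kappa[u]$. So $\mathbf z$ is a tuple $\gamma_1,\dots,\gamma_\rho\in P_l^n$ with $\gamma_i(0)=\mathbf y_0(t_i)$ and $F(\gamma_i)$ constant, and the linear map is a direct sum. Put $c_i=\cork_\tau(\gamma_i)$. Applying \eqref{ker} to each $\gamma_i$, we get
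\[ \sum_ic_i\geq c+d(e-\rho l)-(n-1)(\mu'-1-\rho(\tau-1))\geq c-n\rho.\]
By Lemma \ref{bounded}, the fiber of $\widetilde B$ over $0$ has dimension at most $d\rho l-\epsilon_1(c-n\rho)$. Adding $n\rho$ gives the bound for $\dim B$.\end{proof}

\begin{proof}[Proof of Proposition \ref{curves}] Put $\epsilon=\epsilon_0/10n$, $\epsilon'=\epsilon_1\epsilon/4d$ and $\mu=\lfloor\epsilon e\rfloor$. Take $\tau=\lfloor\epsilon_0l/2n\rfloor$, with $l$ so large that $\mu'\geq2\mu$ and $2n\rho\leq\epsilon_1\mu/2$ for all large $e$. Take $G_0$ from Lemma \ref{bounded}. By Lemma \ref{comb}, the $\bx$ with $\cork_{2\mu}(\bx)>\mu$ form a set of dimension at most $de-\epsilon_1\mu/2\leq d(e-j)$.

For the other $\bx$, put $j'=j(\bx)$. By \eqref{cork} we have $j'\leq\mu$ and $h^1(\cN_\bx(-2\mu))\leq\mu$. Splitting $\cN_\bx$ into line bundles, we get $H^1(\cN_\bx(-\mu))=0$. Hence $\cork_\mu(\bx)=(k-1)j'$, and so $j'\geq j$. As $F(\bx)=t^{ke}$, the common factor of the $x_i$ is $t^{j'}$. The scheme of solutions divisible by $t^{j'}$ has tangent space $H^0(\cN_\bx(-j'))$ at $\bx$, and this has dimension $d(e-j')+n-1$.\end{proof}

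\section{Minor arcs via the zeroes of one summand}\label{s-minor}

Until the final proof of this section we work over $\kappa=\overline\F_q$.

\subsection{The minor arcs on average} Following \cite{Sawin,HL-Waring}, let
\[ \Sing_\alpha=\{a\in V\mid\alpha(a^{k-1}b)=0\textrm{ for all }b\in V\}\]
and let $h(\alpha)$ be its codimension in $V$.

\begin{lemma}\label{dual} If $\Sing_\alpha\neq\{0\}$, then $\alpha$ factors through $(k-1)D$ for an effective divisor $D$ of degree at most $h(\alpha)+2g+ke/p$.\end{lemma}

\begin{proof} We may assume $\alpha\neq0$. Let $a$ be the generic point of a largest component of the projectivization of $\Sing_\alpha$, normalized to take the value $1$ at a suitable point $P\in C(\kappa)$. Let $\Omega$ be the field generated over $\kappa$ by the coordinates of the zeroes of $a$. Then $a$ is defined over $\Omega$, and $\Omega$ has transcendence degree $e-g-h(\alpha)$.

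By Serre duality, $\alpha(b)=\operatorname{res}_P(\phi_0b)$ for a rational section $\phi_0$ of $K_C\otimes L^{-k}$ defined over $\kappa$. Since $a\in\Sing_\alpha$, there is a rational section $y$ of $K_C\otimes L^{-1}$ over $\Omega$, regular away from $P$, with the same polar part at $P$ as $\phi_0a^{k-1}$. Put $\phi=y/a^{k-1}$, so that $\phi-\phi_0$ is regular at $P$.

Let $\partial$ be a $\kappa$-derivation of $\Omega$, extended so as to kill $\kappa(C)$. Then
\[ a^k\partial\phi=a\,\partial y-(k-1)y\,\partial a\]
is regular away from $P$. It is also regular at $P$, because $\partial\phi_0=0$. So it is a regular differential, and the $\partial$ with $\partial\phi=0$ form a space of dimension at least $e-2g-h(\alpha)$ over $\Omega$. A derivation is determined by the way it moves the zeroes of $a$. Hence at least $e-2g-h(\alpha)$ distinct zeroes are moved by some $\partial$ that kills $\phi$.

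At such a zero the order of $\phi$ is divisible by $p$. The poles of $\phi$ away from $P$ have total order at most $(k-1)e$, so at most $ke/p$ of these zeroes are poles. Let $D$ be the part of $\dv(a)$ supported at poles of $\phi$. Its degree is as claimed, and $\alpha$ factors through $(k-1)D$ by the residue theorem. The last condition is constructible in $D$, so we may take $D$ over $\kappa$.\end{proof}

\begin{lemma}\label{average} We have $\pd\cE\leq N+2\nu-5km+O(r)$.\end{lemma}

\begin{proof} By Lemma \ref{dual}, the set of $\alpha$ with $h(\alpha)\leq h$ has dimension at most $kh+O(r)$, and $\deg\alpha>\Delta$ implies $h(\alpha)\geq5km-O(r)$. Both claims are trivial for the $\alpha$ with $\Sing_\alpha=\{0\}$.

Each factor of $U$ is a coset of $V'=H^0(L(-\pi))$. On it, the degree $k$ part of $\alpha(x^k)$ has critical locus $\{a\in V'\mid\alpha(a^{k-1}V')=0\}$. This cone becomes a subset of $\Sing_\alpha$ after imposing $r$ more homogeneous equations. By Lemma \ref{katz} and the K\"unneth formula, $H^i_c(U,\mathcal L_\psi(\alpha\circ F))$ vanishes for $i>2\dim U-nh(\alpha)+O(r)$.

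Since $n>k$, the complex on $\{\deg\alpha>\Delta\}$ with these stalks has perverse degree at most $2\dim U-5km+O(r)$. Finally, $\cE$ is the Fourier transform of its extension by zero, shifted by $[N]$, so Lemma \ref{pd}(4) applies.\end{proof}

\subsection{The blocks} Choose a dense open set $C^\circ\subset C$ and an \'etale map $z\colon C^\circ\to\A^1$. A divisor of degree $k$ on $C^\circ$ pushes forward to the zero divisor of a monic polynomial, which can be written uniquely as
\[ (z-\zeta)^k+\sum_{i=0}^{k-2}y^{(i)}(z-\zeta)^i.\]
Then $(\zeta,y)\in\A^1\times\A^{k-1}$ are \'etale coordinates on $\Sym^kC^\circ$ near each divisor $k[\gamma]$. In these coordinates, the divisors of the form $k[\gamma]$ are locally cut out by $y=0$.

Put $M=e-2m$. Consider the scheme of tuples $(B,A_0,B_1,\dots,B_M)$ with $B\in W\setminus\{0,f\}$, $A_0\in\Sym^{2m}C$, $B_l\in\Sym^kC^\circ$ and
\[ \dv(B)=kA_0+B_1+\dots+B_M.\]
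Let $(\zeta_l,y_l)$ be the coordinates of $B_l$. Let $\Sigma$ be the locus where $B_l=k[\gamma_l]$ for distinct points $\gamma_l$, and $B=a^k$ for some $a\in V$. A line bundle has only finitely many $k$th roots, so $\Sigma$ is open in $\{y_1=\dots=y_M=0\}$. Let $\cP$ be a small open neighborhood of $\Sigma$, in which $\Sigma=y^{-1}(0)$.

Along $\Sigma$, varying the $\zeta_l$ moves the class of $kA_0+\sum B_l$ in every direction of $\operatorname{Pic}C$, since $H^1(\OO(\sum_l[\gamma_l]))=0$. So we may assume that $y\colon\cP\to(\A^{k-1})^M$ is smooth, with
\[ \dim\cP=N-2(k-1)m,\qquad\dim\Sigma=\dim V.\]
We are now in the setting of \S\ref{ss-blocks}. We pull back complexes along the quasi-finite map $c=f-B\colon\cP\to W$ without changing notation.

\begin{lemma}\label{absorb} Let $S$ be a scheme with a family $Z$ of effective divisors on $C$, each of degree at most $\Delta$ and with at most $m$ distinct points. If $\cF$ has period $Z$ and $\cG$ has type II, then $T_\cG\cF=0$ on $S\times\Sigma$.\end{lemma}

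\begin{proof} We work near a point of $S\times\Sigma$. Let $I$ be the set of $l$ with $\gamma_l\in Z$ at this point. Since $\#I\leq m$, there is $l_0\notin I$ with $\cG_{l_0}=\cJ$. Put $D=kA_0+\sum_{l\in I}B_l$, and let $\overline B\in H^0(Z,L^k(-D))$ be the restriction of $B$, viewed as a section of $L^k(-D)$.

Let $\vartheta$ be the map on $S\times\cP$ that records the point of $S$ together with
\[ A_0,\qquad(B_l)_{l\in I},\qquad(y_l)_{l\notin I\cup\{l_0\}},\qquad\overline B.\]
Its target $\mathcal R$ is a vector bundle over the product of $S$ with a smooth variety. Since $\overline B$ determines $c|_Z$, the complex $\cF$ is pulled back from $\mathcal R$. So are the $y_l$ with $l\neq l_0$. By Lemma \ref{blocks}(3), it suffices to show that $(\vartheta,y_{l_0})$ is smooth. Source and target are smooth over $S$, so we may check surjectivity on tangent spaces with $Z$ fixed.

Put $\Gamma=\sum_{l\notin I}[\gamma_l]$. It is disjoint from $Z$, and $H^1(\OO(\Gamma))=H^1(\OO(\Gamma-Z))=0$ for degree reasons. By the first vanishing, any first-order deformation of $A_0$, $(B_l)_{l\in I}$ and $(y_l)_{l\notin I}$ lifts to $\cP$, on adjusting the $\zeta_l$ with $l\notin I$. As $p\nmid k$, the tangent vectors that fix these data are those for which $\dot B/B$ is an arbitrary element of $H^0(\OO(\Gamma))$. By the second vanishing, this space surjects onto $H^0(Z,\OO)$. Since $\overline B$ generates $L^k(-D)$ along $Z$, we can therefore deform $\overline B$ arbitrarily as well.\end{proof}

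The complex $\cK$ does not have a small period. We now show that, away from a small set, the space of solutions locally looks as if it did, even at infinity.

\subsection{The cone of solutions} Let $\infty$ be one of the geometric points of $\pi$. Put $R_j=H^0(C,\OO(j\infty))$ and $R=\bigcup_jR_j$. By Riemann--Roch there is an embedding $L\to\OO(e'\infty)$ with $e\leq e'\leq e+g$ that is an isomorphism at $\infty$. Let $D_0$ be its divisor of zeroes. We thereby regard $V$ and $W$ as subspaces of $R_{e'}$ and $R_{ke'}$. Choose a nonzero $\varpi\in R$ vanishing on $D_0+\pi-\infty$, with a pole of exact order $r'\leq3r$. Whether $\bx\in R_{e'}^n$ lies in $U$ depends only on its value at $\infty$ and its class modulo $\varpi$.

Choose a basis $u_j$ of $R$ in which $u_j$ has a pole of exact order $j$, with leading coefficient $1$ in a fixed uniformizer. Write $u_iu_j=\sum_lb_{ijl}u_l$. For $w\in\A^1$, let $R^{(w)}$ be the vector space $R$ with the product
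\[ u_i*u_j=\sum_lb_{ijl}w^{i+j-l}u_l.\]
For $h=\sum h_lu_l$ regarded as an element of $R_j$, put $h^{(w)}=\sum h_lw^{j-l}u_l$. This is the Rees construction. Adding a smooth point $\infty$ to $\operatorname{Spec}R^{(w)}$ gives a flat family of integral projective curves $C_w$ of arithmetic genus $g$, with $H^0(C_w,\OO(j\infty))=R_j$. For $w\neq0$, the maps $h\mapsto h^{(w)}$ identify $C$ with $C_w$. For $w=0$, the map $u_j\mapsto t^j$ identifies $R^{(0)}$ with a subring of codimension $g$ in $\kappa[t]$.

Let $\widetilde U$ be the affine space of pairs $(\bx,w)$, where $\bx\in R_{e'}^n$ has leading coefficient $\xi(\infty)$. The group $\Gm$ acts by $\lambda\cdot(\bx,w)=(\bx^{(\lambda)},\lambda w)$, with positive weights. Define subsets of $\widetilde U\times W$ by
\[ Y=\{F(\bx)=c^{(w)}\textrm{ in }R^{(w)}\},\qquad Y^\circ=Y\cap\{w\neq0,\ \bx^{(1/w)}\in U\}.\]
They are $\Gm$-stable and $Y^\circ\cong\Gm\times U$. So, if $\rho$ is the projection to $W$,
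\begin{equation}\label{cone} \rho_!\one_{Y^\circ}\cong\cK[-1]\oplus\cK[-2].\end{equation}

Put $\mu=\lfloor\epsilon e'\rfloor$, with $\epsilon$ as in Proposition \ref{curves}. Call a point of $Y$ \emph{bad} if the map
\begin{equation}\label{jacobian} R_{e'-\mu}^n\to R_{ke'-\mu},\qquad\mathbf v\mapsto\textstyle\sum_ix_i^{k-1}v_i,\end{equation}
computed in $R^{(w)}$, has cokernel of dimension at least $(k-1)(m-10r)$. Otherwise call it \emph{good}.

\begin{lemma}\label{bad} For every $c\in W$, the fiber of $Y$ over $c$ has dimension at most $\nu+O(r)$, and its bad points form a closed set of dimension at most $\nu-2m+O(r)$.\end{lemma}

\begin{proof} Both sets are closed and $\Gm$-stable, so each of their components meets the hyperplane $w=0$. It suffices to bound the dimensions there. At $w=0$, $\bx$ is a vector of polynomials in $t$ with leading coefficient $\xi(\infty)$. So $G_0(\bx)\neq0$, and $F(\bx)=F(\xi(\infty))t^{ke'}$. The constant $F(\xi(\infty))$ is nonzero and can be scaled to $1$. The cokernel of \eqref{jacobian} has dimension at most $\cork_\mu(\bx)+ng$. Now apply Proposition \ref{curves} with $j=0$ and with $j=m-O(r)$, and use $d\geq2$.\end{proof}

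\begin{lemma}\label{good} If $\cG$ has type II, then $T_\cG\one_{Y^\circ}$ vanishes at every good point of $Y\times_W\Sigma$.\end{lemma}

\begin{proof} Fix such a point $(\bx,w,c)$. Each $x_i$ with a nonzero leading coefficient defines a Cartier divisor on $C_w\setminus\infty$; in general a nonzero $x_i$ defines one on $C_w$. Assign each common zero of $x_1,\dots,x_n$ to an index $i$ for which the order of $x_i$ there is least. If $w=0$, the only possible common zero is $t=0$, and we measure orders in $\kappa[t]$. Let $D_i$ be the part of the divisor of $x_i$ supported at the points assigned to $i$. Put $D=\sum_iD_i$ and $j=\deg D$. The image of \eqref{jacobian} consists of sections vanishing to at least $k-1$ times these least orders, so its cokernel has dimension at least $(k-1)j-g$. Hence $j\leq m-9r$. Put
\[ Z=kD+\{\varpi^{(w)}=0\}+\infty,\qquad Z_i=Z-(k-1)D_i.\]
Then $\deg Z\leq km$.

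We first construct a local model of $Y$. Let $S_0$ be the scheme of tuples $(w,(D_i),(\overline x_i))$, where the $D_i$ are effective Cartier divisors on $C_w\setminus\infty$ of the same degrees as above, and $\overline x_i\in H^0(Z_i,\OO(e'\infty))$ vanishes on $D_i$ and takes the value $\xi_i(\infty)$ at $\infty$. Here $Z$ and $Z_i$ are defined by the same formulas. Because $\overline x_i$ vanishes on $D_i$, its $k$th power is well defined on $Z$. Let
\[ \mathcal A\subseteq S_0\times W\]
be the closed subscheme where $F(\overline\bx)=c^{(w)}|_Z$.

Let $Y^\dagger$ be the scheme of points of $Y$ together with divisors $D_i$ of these degrees on which the $x_i$ vanish. Near our point, each nonempty $D_i$ is an open and closed subscheme of the finite flat scheme $\{x_i=0\}$. So $Y^\dagger\to Y$ is \'etale there.

We claim that the restriction map $Y^\dagger\to\mathcal A$ is smooth at our point. The lifts of $\overline\bx$ form an affine bundle over $\mathcal A$. In it, $Y^\dagger$ is the zero locus of the section $F(\bx)-c^{(w)}$ of the vector bundle with fibers $H^0(C_w,\OO(ke'\infty-Z))$. The derivative of this section along the fiber is $k$ times the map on global sections induced by
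\begin{equation}\label{twisted} \bigoplus_i\OO(e'\infty-Z_i)\to\OO(ke'\infty-Z),\qquad\mathbf v\mapsto\textstyle\sum_ix_i^{k-1}v_i.\end{equation}
This is a surjection of sheaves: along $D_i$ the $i$th summand surjects, and away from $D$ some $x_i$ is a unit. Let $\cN$ be the kernel of the map $\OO(e'\infty)^n\to\OO(ke'\infty)$ given by the same formula. The kernel of \eqref{twisted} contains $\cN(-Z)$ with torsion quotient, so the claim follows if $H^1(\cN(-Z))=0$. If this group were nonzero, duality would give a nonzero map $\cN\to\omega_{C_w}(Z)$. Multiplying by sections of $\OO(\mu\infty-Z)$, we would get
\[ h^1(\cN(-\mu\infty))\geq\mu-\deg Z-g>km.\]
But $H^1(\cN(-\mu\infty))$ injects into the cokernel of \eqref{jacobian}, and our point is good. This proves the claim.

Each $Z_i$ contains $\infty$ and the divisor of $\varpi^{(w)}$. So the conditions defining $Y^\circ$ are pulled back from a closed subset $S^\circ$ of $S_0\cap\{w\neq0\}$. Put $\mathcal A^\circ=\mathcal A\cap(S^\circ\times W)$. Since $T_\cG$ commutes with smooth pullback, it suffices to prove that $T_\cG\one_{\mathcal A^\circ}=0$ on $S_0\times\Sigma$.

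Over $S^\circ$ we have $C_w=C$, so $D$ defines a map $S^\circ\to\Sym^jC$. Let $S$ be the closure of its graph in $S_0\times\Sym^jC$. Then $S\to S_0$ is proper and $S^\circ$ is open in $S$. The divisors $Z$ extend to the family $kD+\{\varpi=0\}+\infty$ of divisors on $C$ over $S$, and each of these has at most $j+3r+1\leq m$ distinct points. The equation of $\mathcal A^\circ$ involves $c$ only through $c|_Z$. So the sheaf $\one_{\mathcal A^\circ}$ on $S\times W$ has period $Z$, and $T_\cG$ kills it by Lemma \ref{absorb}. We conclude by proper pushforward along $S\to S_0$.\end{proof}

\begin{lemma}\label{remainder} If $\cG$ has type II, then $\pd T_\cG\cK\leq\dim\Sigma+2\nu-m+O(r)$.\end{lemma}

\begin{proof} By Lemma \ref{bad}, the hypothesis of Lemma \ref{blocks}(2) holds for $\one_{Y^\circ}$ with $\beta=\nu+O(r)$. So
\[ \pd T_\cG\one_{Y^\circ}\leq\dim\Sigma+\nu+m+O(r).\]
By Lemmas \ref{bad} and \ref{good}, the support of this complex meets each fiber of $\rho$ in dimension at most $\nu-2m+O(r)$. Lemma \ref{pd}(2) gives
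\[ \pd\rho_!T_\cG\one_{Y^\circ}\leq\dim\Sigma+2\nu-m+O(r).\]
The complexes $\one_{Y^\circ}\otimes\cG$ and $T_\cG\one_{Y^\circ}$ are $\Gm$-equivariant. By Lemma \ref{pd}(5), $\rho_!$ acts on them as $!$-restriction to the zero section, which commutes with $i^!$. Thus $\rho_!T_\cG\one_{Y^\circ}\cong T_\cG\rho_!\one_{Y^\circ}$, and \eqref{cone} finishes the proof.\end{proof}

\subsection{Conclusion of the argument}

\begin{proof}[Proof of Proposition \ref{key}] We first show that
\begin{equation}\label{restricted} \pd(\cE|_\Sigma)\leq\dim\Sigma+2\nu-m+O(r).\end{equation}
By Lemma \ref{blocks}(1), it is enough to prove this bound for $T_\cG\cE$ when $\cG$ has type I or II.

Let $\cG$ have type I. For $\#S\leq m$ we have $\dim\cP_S\geq N-3km$, and $\cP_S\to W$ is quasi-finite. By Lemma \ref{average}, we may take $\beta=2\nu-2km+O(r)$ in Lemma \ref{blocks}(2), which is more than enough.

Let $\cG$ have type II. By \eqref{arcs} and Lemma \ref{remainder}, it remains to bound $T_\cG\cK_\lambda$ for the complexes of Lemma \ref{major-complex}. If $\#\lambda\leq m$, it vanishes by Lemmas \ref{major-complex}(1) and \ref{absorb}. If $\#\lambda>m$, then since $c\neq0$ on $\cP$, Lemma \ref{major-complex}(2) lets us take $\beta=2\nu-2m+4r$ in Lemma \ref{blocks}(2). This proves \eqref{restricted}.

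Let $V^\circ\subseteq V$ be the open set of nonzero $a$ with $a^k\neq f$ that have at least $M$ distinct zeroes in $C^\circ$. The quasi-finite maps $\varphi\colon V^\circ\to W$ and $\Sigma\to W$ have the same image. By \eqref{restricted} and Lemma \ref{pd}(1,2), $H^i_c(V^\circ,\varphi^*\cE)$ vanishes for $i>2\dim V+2\nu-m+O(r)$.

The complement of $V^\circ$ has dimension at most $M=\dim V-2m+O(r)$. By \eqref{arcs} and Lemmas \ref{major-complex}(2) and \ref{bad}, all stalks of $\cE$ lie in degrees at most $2\nu+O(r)$. So the complement contributes only in degrees at most $2\Lambda-4m+O(r)$.\end{proof}

\begin{proof}[Proof of Theorems \ref{intro-poly} and \ref{intro-curve}] We choose $\eta'$ small and then $p_0$ large, so that the error terms in Lemmas \ref{major} and \ref{minor} are each at most $q^{\Lambda-m/4}$, and so that $G_0$ is nonzero modulo $p$. Then
\[ R(\pi,\xi)=q^\Lambda\Bigl(n_\xi\prod_{v\neq\pi}\ell_v(f)+O(q^{-m/4})\Bigr).\]
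From now on implied constants may also depend on $q$, $g$ and $\deg G$.

We sum over the $\xi$ with $G(\xi)\neq0$. By the bound for Gauss sums, the sum of $n_\xi$ over all $\xi$ is $q^{nr}(1+O(q^{-r}))$, and those with $G(\xi)=0$ contribute $O(q^{(n-1)r})$. The proof of Lemma \ref{major} shows that $\ell_\pi(f)=1+O(q^{-r})$. Also $\prod_v\ell_v(f)\gg1$ by \cite[Lemma 3.11]{Sawin}, as $q>(k-1)^4$. Finally, $\Lambda+nr=e(s-k)+(s-1)(1-g)$. So for every $\pi$ of degree $r$, the number of solutions with $G(\bx)|_\pi\neq0$ is
\[ (1+O(q^{-r}))\,q^{e(s-k)+(s-1)(1-g)}\prod_v\ell_v(f).\]

Now average over $\pi$. There are $\gg q^r/r$ closed points of degree $r$, and a nonzero section $G(\bx)$ vanishes at no more than $e\deg G/r=O(1)$ of them. So each solution with $G(\bx)\neq0$ is counted with weight $1+O(rq^{-r})$, and no other solution is counted. This proves Theorem \ref{intro-curve} with $\theta=\eta'/2$, small $e$ being absorbed in the implied constant. Theorem \ref{intro-poly} is the case $C=\mathbb P^1$, $L=\OO(e)$.\end{proof}

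\section{The case of $k+2$ variables}

\begin{proof}[Proof of Proposition \ref{intro-sharp}] Let $X'\subset\mathbb P^{k+1}$ be the hypersurface $\sum_{i=1}^{k+2}x_i^k=0$ over $\overline\F_p$. The lines in $X'$ through a given point are defined by $k$ equations in a projective space of dimension $k$, so $X'$ is covered by lines. The form $G_0$ does not involve $x_{k+2}$, so it does not vanish on $X'$. Choose a line in $X'$ on which $G_0$ does not vanish identically, and choose $q$ so that the line is spanned by vectors $\mathbf u_1,\mathbf u_2\in\F_q^{k+2}$. Choose a nonzero linear form $G_1\in\F_q[x_1,\dots,x_{k+1}]$ vanishing on it.

The vectors $b_1\mathbf u_1+b_2\mathbf u_2$ with $\deg b_i\leq e$ give $q^{2e+2}$ representations of $0$. The form $G_0G_1$ vanishes on all of them. The form $G_0$ vanishes on only $O_{q,G_0}(q^e)$ of them, since its vanishing forces $b_1$ and $b_2$ to be linearly dependent over $\F_q$. So the counts for $G=G_0$ and $G=G_0G_1$ differ by at least $(1-o(1))q^{2e+2}$. For $f=0$, the prediction \eqref{poly-mt} is a constant times $q^{2e}$, the Euler product converging by the local bounds in the proof of Lemma \ref{major}. Hence the two counts cannot both be asymptotic to it.\end{proof}

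\begin{thebibliography}{99}

\bibitem{BBD} A.~A. Beilinson, J.~Bernstein, and P.~Deligne. Faisceaux pervers. \emph{Ast\'erisque}, 100:5--171, 1982.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~D. Hacon, and J.~McKernan. Existence of minimal models for varieties of log general type. \emph{J. Amer. Math. Soc.}, 23:405--468, 2010.

\bibitem{Braden} T.~Braden. Hyperbolic localization of intersection cohomology. \emph{Transform. Groups}, 8:209--216, 2003.

\bibitem{BS} T.~Browning and W.~Sawin. A geometric version of the circle method. \emph{Ann. of Math.}, 191:893--948, 2020.

\bibitem{WeilI} P.~Deligne. La conjecture de Weil I. \emph{Publ. Math. IH\'ES}, 43:273--307, 1974.

\bibitem{WeilII} P.~Deligne. La conjecture de Weil II. \emph{Publ. Math. IH\'ES}, 52:137--252, 1980.

\bibitem{Drinfeld} V.~Drinfeld. On the Grinberg--Kazhdan formal arc theorem. arXiv:math/0203263, 2002.

\bibitem{GH} J.~Glas and L.~Hochfilzer. On a question of Davenport and diagonal cubic forms over $\F_q(t)$. \emph{Math. Ann.}, 2025.

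\bibitem{HMX} C.~D. Hacon, J.~McKernan, and C.~Xu. ACC for log canonical thresholds. \emph{Ann. of Math.}, 180:523--571, 2014.

\bibitem{HL-genus} M.~Hase-Liu. A higher genus circle method and an application to geometric Manin's conjecture. arXiv:2402.10498, 2024.

\bibitem{HL-Birch} M.~Hase-Liu. Birch's theorem over function fields with quadratically many variables. arXiv:2608.27285, 2026.

\bibitem{HL-Waring} M.~Hase-Liu. The asymptotic in Waring's problem over function fields beyond twice the degree. arXiv:2609.11888, 2026.

\bibitem{Hooley} C.~Hooley. On the number of points on a complete intersection over a finite field. With an appendix by N.~M. Katz. \emph{J. Number Theory}, 38:338--358, 1991.

\bibitem{JLR} E.~Jovinelly, B.~Lehmann, and E.~Riedl. Finding large families of rational curves through Bend-and-Break. arXiv:2608.27696, 2026.

\bibitem{Katz1999} N.~M. Katz. Estimates for ``singular'' exponential sums. \emph{Int. Math. Res. Not.}, 1999(16):875--899, 1999.

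\bibitem{Katz2001} N.~M. Katz. Sums of Betti numbers in arbitrary characteristic. \emph{Finite Fields Appl.}, 7:29--44, 2001.

\bibitem{KM} J.~Koll\'ar and S.~Mori. \emph{Birational Geometry of Algebraic Varieties}. Cambridge University Press, 1998.

\bibitem{Kubota} R.~M. Kubota. Waring's problem for $\F_q[x]$. \emph{Dissertationes Math.}, 117, 1974.

\bibitem{Laumon} G.~Laumon. Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil. \emph{Publ. Math. IH\'ES}, 65:131--210, 1987.

\bibitem{LRT} B.~Lehmann, E.~Riedl, and S.~Tanimoto. Non-free curves on Fano varieties. arXiv:2304.05438, 2023.

\bibitem{MM} Y.~Miyaoka and S.~Mori. A numerical criterion for uniruledness. \emph{Ann. of Math.}, 124:65--69, 1986.

\bibitem{Mumford} D.~Mumford. Pathologies III. \emph{Amer. J. Math.}, 89:94--104, 1967.

\bibitem{Pugin} T.~Pugin. \emph{An Algebraic Circle Method}. PhD thesis, Columbia University, 2011.

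\bibitem{Sawin} W.~Sawin. The asymptotic in Waring's problem over function fields via a singular locus in the circle method. \emph{Geom. Funct. Anal.}, 36(2):642--706, 2026. arXiv:2412.14053.

\bibitem{Yamagishi} S.~Yamagishi. The asymptotic formula for Waring's problem in function fields. \emph{Int. Math. Res. Not.}, 2016(23):7137--7178, 2016.

\end{thebibliography}

\end{document}
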